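\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Acyclic 2-complexes and embeddings into 4-space]
{Acyclicity of 2-complexes away from a prime and embeddings into 4-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assertion}{Assertion}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\eu}{\mathrm{eu}}

\begin{document}

\begin{abstract}
For $k\neq 2$, a finite $k$-complex that is acyclic modulo $2$ embeds in $\R^{2k}$.
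For $k=2$, Kranjc obtained a topological embedding under the stronger assumption of acyclicity over $\Z$.
We show that in this dimension no prime can be left out of the assumption.
For each prime $p$ we construct a finite $2$-complex whose reduced homology is a finite $p$-group
and which has no topological embedding into $\R^4$.
In particular, a $2$-complex that is acyclic modulo $2$ need not embed in $\R^4$.
The obstruction is a Borsuk--Ulam type theorem for configurations of $p$ points.
As a consequence, we determine the commutative rings over which
acyclicity of a finite $2$-complex implies embeddability into $\R^4$.
\end{abstract}

\maketitle

\section*{Introduction}

In the 1930s van Kampen \cite{vK} found an obstruction to embedding a finite $k$-complex $K$ into $\R^{2k}$.
Shapiro \cite{Sh} and Wu \cite{Wu} proved that it is complete for $k\geq 3$.
The obstruction has order at most two, and it vanishes when $H_k(K;\Z/2)=0$.
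Thus for $k\neq2$ every $k$-complex that is acyclic modulo $2$ embeds in $\R^{2k}$.

Embeddings of acyclic $2$-complexes into $\R^4$ have been studied since the work of Curtis \cite{Cu}.
Using Freedman's theory, Kranjc showed that $K$ embeds topologically in $\R^4$
if it is acyclic over $\Z$ \cite{Kr1}, and more generally if $H^2(K;\Z)$ is cyclic \cite{Kr2}.
On the other hand, Freedman, Krushkal and Teichner \cite{FKT} proved that
van Kampen's obstruction is incomplete for $k=2$.
Further examples are due to Segal, Skopenkov and Spie\.z \cite{SSS}
and to Avramidi and Nguyen Phan \cite{AN}, who used pseudo-projective planes of odd order to obstruct PL embeddings.
Higher obstructions were defined by Krushkal \cite{Kru} with Massey products,
and by Arone and Krushkal \cite{AK} with configuration spaces of three or more points.
All the non-embeddable $2$-complexes that we know from the literature carry nonzero $2$-cycles modulo $2$.
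This leaves the question whether acyclicity modulo $2$ suffices in dimension four, as it does in the other dimensions,
and if not, which primes matter.

In this paper we show that every prime matters.

Our first theorem concerns equivariant maps.
Fix a prime $p$ and set $G=\Z/p$.
Let $u\in H^2(BG;\F_p)$ be the Euler class of the standard character $G\subset U(1)$.
We also write $u$ for its image in the Borel cohomology $H^*_G(Y;\F_p)$ of a $G$-space $Y$.
The group $G$ acts by cyclic permutations on the space $\Conf_p(\R^4)$ of ordered $p$-tuples of distinct points of $\R^4$.

\begin{maintheorem}\label{thm:BU}
Let $Y_0\to Y_1\to\cdots\to Y_{p-1}$ be $G$-maps of $G$-CW complexes,
each of which induces the zero map on ordinary mod $p$ cohomology in all odd degrees.
If there exists a $G$-map $Y_{p-1}\to\Conf_p(\R^4)$, then $u^p=0$ in $H^{2p}_G(Y_0;\F_p)$.
\end{maintheorem}

For odd $p$ the class $u^p$ is nonzero on $\Conf_p(\R^4)$ itself; see \cite{BLZ}.
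Hence Theorem \ref{thm:BU} does not follow from the usual comparison of cohomological indices.

In the second theorem we apply this to the following complexes.
Let $V$ be a finite ordered set and $q$ a positive integer.
Start with the complete graph on $V$.
For each triple $\sigma=\{a<b<c\}$ in $V$, attach a loop $c_\sigma$ at $a$,
and then attach a $2$-cell $e_\sigma$ along the closed edge path
\begin{equation}\label{eq:cell}
\partial\sigma\cdot c_\sigma^{-q},
\end{equation}
where $\partial\sigma$ is the path $a\to b\to c\to a$.
We denote the result by $K(V,q)$.

\begin{maintheorem}\label{thm:K}
If $|V|=p^2+3p-1$, then $K(V,p^p)$ has no topological embedding into $\R^4$.
It does not even have an almost embedding in the sense of Definition \ref{def:almost}.
\end{maintheorem}

After attaching some disks to $K(V,p^p)$, we obtain our main result.

\begin{maincorollary}\label{cor:main}
For every prime $p$ there exists a finite connected simplicial $2$-complex $X_p$
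that has no topological embedding into $\R^4$ and satisfies
\[
H_2(X_p;\Z)=0,\qquad H_1(X_p;\Z)\cong(\Z/p^p)^{m},\qquad m=\binom{p^2+3p-2}{3}.
\]
In particular, for odd $p$ the complex $X_p$ is acyclic modulo $2$.
\end{maincorollary}

For $p=2$, examples of this kind are within the reach of van Kampen's obstruction.
To our knowledge none was known for any odd prime.
Together with Kranjc's theorem, Corollary \ref{cor:main} settles the topological embedding problem
for acyclic $2$-complexes over every coefficient ring (Corollary \ref{cor:ring}).
The existence of PL embeddings for contractible or $\Z$-acyclic $2$-complexes (see \cite{AB,Cu})
is a separate problem, which we do not address.

The paper has four sections.
Section 1 fixes the terminology and states two known theorems.
Theorem \ref{thm:BU} is proved in Section 2, and Theorem \ref{thm:K} in Section 3.
Section 4 contains the proof of Corollary \ref{cor:main} and its consequences.

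Chains, homology and cohomology have coefficients in $\F_p$ when no coefficients are shown.

\section{Almost embeddings and deleted products}

The attaching maps \eqref{eq:cell} are edge paths, so $K(V,q)$ can be triangulated.
We work with its given cell structure.
To each cell we assign a subset of $V$, called its \emph{support}.
The support of a vertex or of an edge of the complete graph is its set of vertices,
and the support of both $c_\sigma$ and $e_\sigma$ is $\sigma$.
We also use the $2$-skeleton $\Delta(V)$ of the simplex with vertex set $V$,
in which the support of a face is its set of vertices.

Let $K$ be $K(V,q)$ or $\Delta(V)$.
For $S\subset V$, the cells with support in $S$ form a subcomplex $K_S$.
If $S\cap T=\emptyset$, then $K_S\cap K_T=\emptyset$.

\begin{definition}\label{def:almost}
A continuous map $f\colon K\to\R^4$ is an \emph{almost embedding}
if $f(K_S)\cap f(K_T)=\emptyset$ for all disjoint subsets $S,T\subset V$.
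The \emph{deleted product} $D(K)\subset K^p$ is the union of the subcomplexes
$K_{S_1}\times\cdots\times K_{S_p}$ with $S_1,\dots,S_p$ pairwise disjoint.
\end{definition}

Every embedding is an almost embedding.
The group $G$ acts on $D(K)$ by cyclic permutations of the factors, and it permutes the cells freely.
An almost embedding induces a $G$-map $D(K)\to\Conf_p(\R^4)$.

\begin{remark}\label{rem:chains}
The cellular chain complex $C_*(D(K))$ is the subcomplex of $C_*(K)^{\otimes p}$
spanned by the tensors of cells with pairwise disjoint supports, and $G$ acts with the usual Koszul signs.
We say that a chain map \emph{preserves supports} if it sends $C_*(K_S)$ into $C_*(K'_S)$ for every $S$.
The $p$-th tensor power of such a map restricts to a $G$-equivariant chain map $C_*(D(K))\to C_*(D(K'))$.
We will use chain maps of this kind that are not induced by continuous maps,
as in the homological almost embeddings of \cite{GPPTW}.
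\end{remark}

We need the following two theorems.

\begin{theorem}[B\'ar\'any, Shlosman and Sz\H{u}cs \cite{BSS}]\label{thm:BSS}
For $N\geq p$, the space of ordered $p$-tuples of points lying in pairwise disjoint faces of an $N$-simplex
is $(N-p)$-connected.
\end{theorem}

\begin{theorem}[Bott and Samelson \cite{BS}]\label{thm:BS}
If $W$ is homotopy equivalent to a finite wedge of $3$-spheres,
then the Pontryagin ring $H_*(\Omega W)$ is the tensor algebra on $H_2(\Omega W)\cong H_3(W)$.
\end{theorem}

\section{Proof of Theorem \ref{thm:BU}}

We construct a fibration over $\Conf_p(\R^4)$ on whose total space $u^p$ vanishes,
and then examine the differentials that can kill $u^p$ in its spectral sequence.
Indices $i$ are read modulo $p$, and $Y_{hG}$ denotes the Borel construction of a $G$-space $Y$.

\subsection{The space of pinch maps}

Fix a base point $y_0\in S^3$.
Let $W$ be the space formed by $p$ arcs with a common initial point $*$
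and $p$ copies of $S^3$, where the $i$-th copy is attached at $y_0$ to the end of the $i$-th arc.
An element $g\in G$ acts on $W$ by sending the $i$-th arc and sphere to the $(i+g)$-th ones.
Let $\Pi\subset\Omega^3W$ be the space of based maps $S^3\to W$
whose integral homology class is the sum of the $p$ spheres.
It is path-connected, since $\pi_3(W)\cong H_3(W;\Z)$, and $G$ acts on it through $W$.

\begin{lemma}\label{lem:pinch}
We have $u^p=0$ in $H^{2p}_G(\Pi)$.
\end{lemma}

\begin{proof}
Let $I\cong H_G^*(\Omega W,*)$ be the kernel of the restriction from $H_G^*(\Omega W)$ to the constant loop.
We first show that
\begin{equation}\label{eq:uI}
u\cdot I=0.
\end{equation}
By Theorem \ref{thm:BS}, the reduced homology of $\Omega W$ has a basis
consisting of the nonempty words in $p$ letters.
The group $G$ permutes the letters freely, and therefore permutes these words freely.
Hence $H^t(\Omega W,*)$ is a free $\F_p[G]$-module for every $t$.
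The spectral sequence
\[
H^s(G;H^t(\Omega W,*))\Longrightarrow H_G^{s+t}(\Omega W,*)
\]
is then concentrated in the column $s=0$.
It follows that the ideal $I$ injects into the ordinary cohomology $H^*(\Omega W)$.
Since $u$ maps to zero there, we get \eqref{eq:uI}.

For a complex line bundle $L$ over a $G$-space $Z$, with no action on $L$ assumed,
let $L^+$ be the $G$-vector bundle whose fiber at $z$ is $\bigoplus_{g\in G}L_{gz}$.
This construction depends only on the isomorphism class of $L$, and it commutes with pullback by $G$-maps.
If $G$ acts trivially on $Z$, then $L^+\cong L\otimes\C[G]$.
We write $\eu(L^+)\in H_G^{2p}(Z)$ for the mod $p$ equivariant Euler class.
It is a form of the Evens norm \cite{Ev} of $c_1(L)$.

Let $a\in H^2(\Omega W;\Z)$ be the class that takes the value $1$
on the generator corresponding to the first sphere of $W$, and $0$ on the other generators.
Let $L$ be a line bundle over $\Omega W$ with $c_1(L)=a$.
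At the constant loop the fiber of $L^+$ is the regular representation, which has a trivial summand.
Thus $\eu(L^+)\in I$, and \eqref{eq:uI} gives
\begin{equation}\label{eq:ue}
u\cdot\eu(L^+)=0.
\end{equation}

The identification $\Omega^3W=\Omega^2(\Omega W)$ gives an evaluation map
$\psi\colon\Pi\times S^2\to\Omega W$.
It is a $G$-map, where $G$ acts trivially on $S^2$.
The map $\psi$ is constant on $\Pi\times\{*\}$.
By the definition of $\Pi$, the class $\psi^*a$ restricts to a generator $\iota\in H^2(S^2;\Z)$ on each slice $\{\varphi\}\times S^2$.
Hence $\psi^*a=1\times\iota$, and $\psi^*L$ is isomorphic to the pullback of a line bundle $H$ over $S^2$ with $c_1(H)=\iota$.
Therefore $\psi^*L^+$ is the pullback of $H\otimes\C[G]$.
Splitting $\C[G]$ into characters and using $\iota^2=0$, we obtain
\[
\psi^*\eu(L^+)=\prod_{j=0}^{p-1}(\iota+ju)=-\iota\,u^{p-1}
\]
in $H_G^*(\Pi\times S^2)=H_G^*(\Pi)\otimes H^*(S^2)$.
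By \eqref{eq:ue} we have $\iota\,u^p=0$, and so $u^p=0$ in $H_G^*(\Pi)$.
\end{proof}

\subsection{A fibration over the configuration space}

Set $\mathcal C=\Conf_p(\R^4)$, with the action $(gx)_i=x_{i-g}$.
This space is simply connected.
For $x\in\mathcal C$ put $F_x=\R^4\setminus\{x_1,\dots,x_p\}$.
The spaces $F_x$ form a locally trivial bundle over $\mathcal C$ \cite{FN}.
Define maps $S^3\to F_x$ by
\[
s_{x,\infty}(y)=\Bigl(1+\max_k|x_k|\Bigr)y,\qquad
s_{x,i}(y)=x_i+\frac13\Bigl(\min_{k\neq l}|x_k-x_l|\Bigr)y.
\]
The spheres $s_{x,1},\dots,s_{x,p}$ represent a basis of $H_3(F_x;\Z)$, and $s_{x,\infty}$ represents their sum.
We take $s_{x,\infty}(y_0)$ as the base point of $F_x$.

Let $P_i$ be the space of pairs $(x,\gamma_i)$,
where $x\in\mathcal C$ and $\gamma_i$ is a path in $F_x$ from the base point to $s_{x,i}(y_0)$.
The projection $P_i\to\mathcal C$ is a fibration with fiber homotopy equivalent to $\Omega F_x\simeq\Omega W$.
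Set
\[
P=P_1\times_{\mathcal C}\cdots\times_{\mathcal C}P_p .
\]
The group $G$ acts on $P$ by permuting the points and the paths simultaneously.

\begin{lemma}\label{lem:P}
We have $u^p=0$ in $H_G^{2p}(P)$.
\end{lemma}

\begin{proof}
A point $z=(x,\gamma_1,\dots,\gamma_p)$ of $P$ determines a based map $h_z\colon W\to F_x$,
given by $\gamma_i$ on the $i$-th arc and by $s_{x,i}$ on the $i$-th sphere.
It is an integral homology isomorphism between simply connected spaces, and hence a homotopy equivalence.
We have $h_{gz}\circ g=h_z$ and $s_{gx,\infty}=s_{x,\infty}$ for $g\in G$.

Let $Q$ be the space of triples $(z,\varphi,\eta)$, where $z\in P$ lies over $x$,
$\varphi\in\Omega^3W$, and $\eta$ is a based homotopy in $F_x$ from $h_z\circ\varphi$ to $s_{x,\infty}$.
We let $G$ act by $g(z,\varphi,\eta)=(gz,g\circ\varphi,\eta)$.
The map $Q\to P\times\Omega^3W$ is a pullback of a fiberwise path fibration, so $Q\to P$ is a fibration.
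Its fiber over $z$ is a homotopy fiber of the equivalence $\Omega^3h_z$, and is weakly contractible.
Thus $H_G^*(P)\to H_G^*(Q)$ is an isomorphism.

Since $s_{x,\infty}$ is homologous to the sum of the $s_{x,i}$,
the map $\varphi$ belongs to $\Pi$ for every point $(z,\varphi,\eta)$ of $Q$.
We therefore have a $G$-map $Q\to\Pi$, and the claim follows from Lemma \ref{lem:pinch}.
\end{proof}

The fibration $P_{hG}\to\mathcal C_{hG}$ has the same fibers as $P\to\mathcal C$, and they are path-connected.
As $\pi_1(\mathcal C_{hG})=G$, the $t$-th cohomology of the fibers defines an $\F_p[G]$-module $\mathcal H^t$.

\begin{lemma}\label{lem:free}
The module $\mathcal H^t$ is zero for odd $t$.
For $0<t<2p$ it is a free $\F_p[G]$-module of finite rank.
\end{lemma}

\begin{proof}
Since $\mathcal C$ is simply connected, the cohomology of the fibers of $P_i\to\mathcal C$ is a constant system $A_i^*$.
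By Theorem \ref{thm:BS}, it is finite-dimensional in each degree and zero in odd degrees.
The K\"unneth formula gives
\[
\mathcal H^t=\bigoplus A_1^{t_1}\otimes\cdots\otimes A_p^{t_p},
\]
where the sum is over the tuples of even numbers $t_i\geq0$ with $t_1+\cdots+t_p=t$.
This proves the first statement.
An element $g\in G$ carries $P_i$ to $P_{i+g}$, so $G$ permutes the summands by permuting the tuples cyclically.
If $0<t<2p$, then none of the tuples is constant.
Since $p$ is prime, $G$ permutes the summands freely, and $\mathcal H^t$ is free.
\end{proof}

\subsection{The spectral sequences}

Let $Y_0\to\cdots\to Y_{p-1}\to\mathcal C$ be as in Theorem \ref{thm:BU}.
Pull back $P_{hG}\to\mathcal C_{hG}$ to $(Y_j)_{hG}$,
and let ${}^jE_r^{s,t}$ be the Serre spectral sequence of the resulting fibration.
Thus ${}^jE_2^{s,t}=H^s((Y_j)_{hG};\mathcal H^t)$ and ${}^jE_2^{s,0}=H_G^s(Y_j)$.

\begin{assertion}\label{as:zero}
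Suppose that $s+t=2p-1$ and $t>0$.
Then the map ${}^jE_r^{s,t}\to{}^{j-1}E_r^{s,t}$ is zero for all $r\geq2$ and $1\leq j\leq p-1$.
\end{assertion}

\begin{proof}
The maps on later pages are induced by those on the second page, so we may assume $r=2$.
If $t$ is odd, both groups vanish by Lemma \ref{lem:free}.
If $t$ is even, then $0<t<2p$ and $\mathcal H^t\cong\F_p[G]^{\,n}$ for some $n$.
Shapiro's lemma gives an isomorphism ${}^jE_2^{s,t}\cong H^s(Y_j)^n$, which is natural in $Y_j$.
Since $s$ is odd in this case, the map is zero by hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BU}]
Assume that $u^p\neq0$ in $H_G^{2p}(Y_0)$.
Then $u^p$ is a nonzero element of ${}^jE_2^{2p,0}$ for every $j$.
By Lemma \ref{lem:P}, it vanishes on the total space of the fibration over $(Y_j)_{hG}$,
and so it is zero in ${}^jE_\infty^{2p,0}$.
Let $r_j$ be the last page on which it is nonzero.
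Then
\[
u^p=d_{r_j}(z_j)\quad\text{for some } z_j\in{}^jE_{r_j}^{2p-r_j,\,r_j-1}.
\]
The odd rows vanish, and therefore $r_j\in\{3,5,\dots,2p-1\}$.

For $j\geq1$, Assertion \ref{as:zero} shows that $z_j$ maps to zero in the spectral sequence of $Y_{j-1}$.
Hence $u^p=0$ in ${}^{j-1}E_{r_j}^{2p,0}$, which means that $r_{j-1}<r_j$.
We have found $p$ distinct numbers $r_0<r_1<\cdots<r_{p-1}$ in a set with $p-1$ elements.
This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:K}}

In this section we show that the deleted products of the complexes $K(V,q)$ supply
a sequence as in Theorem \ref{thm:BU} on which $u^p$ does not vanish.

\subsection{Comparison with the 2-skeleton of a simplex}

Assume that $p$ divides $q$.
Collapsing every loop $c_\sigma$ to its vertex gives a cellular map
\[
\kappa\colon K(V,q)\to\Delta(V),
\]
which sends $e_\sigma$ onto the triangle $\sigma$ with degree one.
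By \eqref{eq:cell}, the boundary of $e_\sigma$ is $\partial\sigma$ modulo $p$.
Hence there is a chain map
\[
\lambda\colon C_*(\Delta(V))\to C_*(K(V,q))
\]
which is the identity on the complete graph and sends $\sigma$ to $e_\sigma$.
Both $\kappa_\#$ and $\lambda$ preserve supports, and $\kappa_\#\circ\lambda=\mathrm{id}$.

For an inclusion $V\subset V'$ of ordered sets we define a cellular map
\[
\theta\colon K(V,q)\to K(V',pq).
\]
It is the inclusion on the complete graph, and it wraps each $c_\sigma$ around $c_\sigma$ exactly $p$ times.
It then takes the attaching path of $e_\sigma$ to the attaching path of $e_\sigma$,
so it extends by a map $e_\sigma\to e_\sigma$ of degree one.
The map $\theta$ sends $K(V,q)_S$ into $K(V',pq)_S$ for every $S\subset V$,
and therefore induces a $G$-map of deleted products.
Since $\theta_\#(c_\sigma)=p\,c_\sigma=0$, we have
\begin{equation}\label{eq:factor}
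\theta_\#=\lambda\circ i\circ\kappa_\#,
\end{equation}
where $i\colon C_*(\Delta(V))\to C_*(\Delta(V'))$ is the inclusion.

\begin{lemma}\label{lem:odd}
Suppose that $p$ divides $q$ and $|V'\setminus V|\geq p$.
Then the map $D(K(V,q))\to D(K(V',pq))$ induced by $\theta$ is zero on cohomology in odd degrees.
\end{lemma}

\begin{proof}
We work over a field, so we may consider homology instead.
By \eqref{eq:factor} and Remark \ref{rem:chains}, it suffices to show that
\[
i^{\otimes p}\colon C_*(D(\Delta(V)))\to C_*(D(\Delta(V')))
\]
is zero on homology in odd degrees.

Choose distinct vertices $v_1,\dots,v_p\in V'\setminus V$.
Define $h_k\colon C_*(\Delta(V))\to C_{*+1}(\Delta(V'))$ to be the cone from $v_k$ on vertices and edges, and zero on triangles.
The chain map $\pi_k=i-\partial h_k-h_k\partial$ sends every vertex to $v_k$ and every edge to zero.
The formula
\[
\sum_{k=1}^p\pi_1\otimes\cdots\otimes\pi_{k-1}\otimes h_k\otimes i\otimes\cdots\otimes i,
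\]
read with Koszul signs, defines a chain homotopy between $i^{\otimes p}$ and $\pi_1\otimes\cdots\otimes\pi_p$.
In each term the support of the $k$-th factor can gain only the vertex $v_k$.
Hence pairwise disjoint supports stay pairwise disjoint, and the homotopy restricts to the deleted products.
A cell of odd dimension in $D(\Delta(V))$ has an edge among its factors,
so $\pi_1\otimes\cdots\otimes\pi_p$ vanishes in odd degrees.
\end{proof}

\subsection{Nonvanishing of $u^p$}

For $\Delta(V)$, the next lemma is a cohomological form of the generalized van Kampen--Flores theorem
of Sarkaria \cite{Sa} and Volovikov \cite{Vo}.
We prove it by the constraint method of Blagojevi\'c, Frick and Ziegler \cite{BFZ}.

\begin{lemma}\label{lem:index}
If $|V|=4p-1$ and $p$ divides $q$, then $u^p\neq0$ in $H_G^{2p}(D(K(V,q)))$.
\end{lemma}

\begin{proof}
Let $T$ be the complex of ordered $p$-tuples of points in pairwise disjoint faces of the full simplex on $V$,
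and let $Z=D(\Delta(V))\subset T$.
By Theorem \ref{thm:BSS} with $N=4p-2$, the space $T$ is $(3p-2)$-connected.
Hence $H^{3p-1}(BG)\to H_G^{3p-1}(T)$ is injective.

Let $U$ be the quotient of the permutation representation $\R^p$ by the diagonal line,
and let $\varepsilon\in H^{p-1}(BG)$ be its mod $p$ Euler class.
For odd $p$, the representation $U$ is a sum of nontrivial complex characters,
so $\varepsilon$ is a nonzero multiple of $u^{(p-1)/2}$.
For $p=2$, the class $\varepsilon$ generates $H^1(BG)$.
Multiplication by $u$ is injective on $H^*(BG)$, so in both cases
\begin{equation}\label{eq:nonzero}
\varepsilon\,u^p\neq0\quad\text{in } H_G^{3p-1}(T).
\end{equation}

Let $\delta$ be the distance function from the $2$-skeleton of the simplex.
Consider the $G$-map $T\to U$ given by
\[
(x_1,\dots,x_p)\mapsto(\delta(x_1),\dots,\delta(x_p)).
\]
Among any $p$ pairwise disjoint faces one has at most three vertices, because $|V|<4p$.
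Thus some $\delta(x_i)$ is always zero, and the zero set of this map is exactly $Z$.
It follows that $\varepsilon$ vanishes on $T\setminus Z$.
If $u^p$ vanished on the subcomplex $Z$, it would vanish on an invariant open neighborhood of $Z$.
The product $\varepsilon u^p$ would then vanish on $T$, contrary to \eqref{eq:nonzero}.
Therefore $u^p\neq0$ in $H_G^{2p}(Z)=H^{2p}(Z/G)$.

The map $\kappa$ induces a $G$-map $D(K(V,q))\to Z$,
whose chain map has the equivariant right inverse $\lambda^{\otimes p}$.
Since $G$ permutes the cells freely, the chain complexes of the quotient spaces are obtained by taking coinvariants.
Hence the chain map of $D(K(V,q))/G\to Z/G$ also has a right inverse,
and the induced map on cohomology is injective.
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
Choose subsets $V_0\subset V_1\subset\cdots\subset V_{p-1}=V$ with $|V_j|=4p-1+jp$.
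This is possible because $4p-1+(p-1)p=p^2+3p-1$.
Set
\[
Y_j=D(K(V_j,p^{\,j+1})).
\]
The maps $\theta$ induce $G$-maps $Y_0\to Y_1\to\cdots\to Y_{p-1}$,
which are zero on odd cohomology by Lemma \ref{lem:odd}.
An almost embedding of $K(V,p^p)$ into $\R^4$ would give a $G$-map $Y_{p-1}\to\Conf_p(\R^4)$.
Theorem \ref{thm:BU} would then give $u^p=0$ in $H_G^{2p}(Y_0)$, contradicting Lemma \ref{lem:index}.
\end{proof}

\section{Applications}

We now turn to acyclic complexes.

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $|V|=p^2+3p-1$ and $q=p^p$, and fix $v\in V$.
Attach a disk $d_\sigma$ to $K(V,q)$ along $c_\sigma$ for every triple $\sigma$ containing $v$.
Let $X_p$ be a triangulation of the resulting complex.
It contains $K(V,q)$, so it does not embed in $\R^4$ by Theorem \ref{thm:K}.

Let $A$ be the union of the complete graph and the cells $c_\sigma$, $d_\sigma$, $e_\sigma$ with $v\in\sigma$.
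Contracting the closed disks $d_\sigma$ turns $A$ into the cone with apex $v$ over the complete graph on $V\setminus\{v\}$.
Thus $A$ is contractible, and $X_p\simeq X_p/A$.
By \eqref{eq:cell}, the quotient $X_p/A$ is a wedge of Moore spaces $S^1\cup_q D^2$,
one for each triple in $V\setminus\{v\}$.
There are $m=\binom{|V|-1}{3}$ such triples, and the homology of $X_p$ is as stated.
\end{proof}

For a commutative ring $\Lambda$ with $1\neq0$,
we call a complex \emph{$\Lambda$-acyclic} if its reduced homology with coefficients in $\Lambda$ vanishes.

\begin{corollary}\label{cor:ring}
The following conditions on $\Lambda$ are equivalent.
\begin{enumerate}
\item Every finite $\Lambda$-acyclic simplicial $2$-complex embeds topologically in $\R^4$.
\item No prime number is invertible in $\Lambda$.
\end{enumerate}
\end{corollary}

\begin{proof}
If a prime $p$ is invertible in $\Lambda$, then $X_p$ is $\Lambda$-acyclic, and (1) fails.

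Assume (2), and let $K$ be a finite $\Lambda$-acyclic $2$-complex.
The universal coefficient theorem gives $\widetilde H_i(K;\Z)\otimes\Lambda=0$ for every $i$.
A nonzero finitely generated abelian group maps onto $\Z/p$ for some prime $p$,
so its tensor product with $\Lambda$ maps onto $\Lambda/p\Lambda\neq0$.
Hence $K$ is $\Z$-acyclic.
By Kranjc's theorem \cite{Kr1,Kr2}, every finite $\Z$-acyclic $2$-complex embeds topologically in $\R^4$.
\end{proof}

In particular, there is no field over which acyclicity implies embeddability into $\R^4$.
Checking finitely many fields at once does not help either,
since $X_p$ is acyclic over every field of characteristic different from $p$.
For comparison, we recall the standard argument showing that the prime $2$ suffices in higher dimensions.

\begin{proposition}\label{prop:vK}
Let $K$ be a finite simplicial $k$-complex with $k\geq2$ and $H_k(K;\Z/2)=0$.
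Then its integral van Kampen obstruction vanishes.
If $k\geq3$, then $K$ embeds piecewise linearly in $\R^{2k}$.
\end{proposition}

\begin{proof}
Let $B$ be the quotient of the twofold simplicial deleted product of $K$ by the exchange of the factors.
The obstruction lies in $H^{2k}(B;\Z)$ and has order at most two.
The preimage of a nonzero $2k$-cycle of $B$ modulo $2$ would be a nonzero $2k$-cycle of $K\times K$ modulo $2$.
No such cycle exists, by the K\"unneth formula.
As $\dim B\leq2k$, we get
\[
H^{2k}(B;\Z)\otimes\Z/2=H^{2k}(B;\Z/2)=0.
\]
Thus $H^{2k}(B;\Z)$ is finite of odd order, and the obstruction is zero.
The last statement follows from the completeness of the obstruction for $k\geq3$ \cite{Sh,Wu}; see also \cite{FKT}.
\end{proof}

Proposition \ref{prop:vK} applies to $X_p$ for odd $p$,
and yields a new form of the incompleteness of van Kampen's obstruction.

\begin{corollary}
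For every odd prime $p$, the complex $X_p$ has vanishing van Kampen obstruction
and has no nonzero $2$-cycle over $\Z$ or over any field of characteristic different from $p$.
Nevertheless it has no topological embedding into $\R^4$.
\end{corollary}

\end{document}
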